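\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\def\xR{\mathbf{R}}
\def\xZ{\mathbf{Z}}
\def\id{\mathrm{id}}
\def\eps{\varepsilon}
\def\cD{\mathcal{D}}
\def\cA{\mathcal{A}}
\numberwithin{equation}{section}

\title{A sharp simplicity theorem for groups of Sobolev diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
On a connected $n$-manifold, consider the compactly supported $C^1$ diffeomorphisms which are isotopic to the identity and of Sobolev class $W^{s,p}$, where $s>1$ and $1\le p<\infty$. We prove that they form a simple group if and only if $(s,p)\ne(n+1,1)$. Thus the identity components of the Ebin--Marsden groups are simple, while the index $n+1$, left out of Mather's theorem, produces a group that is not perfect in every dimension. For the positive part we show that the tame estimate given by paracomposition holds at each frequency separately.
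\end{abstract}

\section{Introduction}
\subsection{The groups}
Let $M$ be a connected smooth manifold of dimension $n\ge1$, without boundary. Fix $s>1$ and $1\le p<\infty$, and let $E$ be one of the following spaces:
\begin{itemize}
\item[(S)] the Sobolev space $W^{s,p}(\xR^n)$, with $s$ an integer;
\item[(B)] the Besov space $B^s_{p,q}(\xR^n)$, with $1\le q\le p$.
\end{itemize}
The fractional Sobolev spaces $W^{s,p}=B^s_{p,p}$, and in particular $H^s$, belong to the family (B).

We denote by $\cD^E(M)$ the set of $C^1$ diffeomorphisms $f$ of $M$ with two properties. First, $f$ is joined to the identity by a continuous path of $C^1$ diffeomorphisms supported in a fixed compact set. Second, $f$ is of class $E$, meaning that $v\circ f\in E_{loc}(M)$ for every $v\in C^\infty(M)$. This set is a group (Lemma \ref{frag}). We write $[f,g]=fgf^{-1}g^{-1}$, and recall that a group is \emph{perfect} if its commutators generate it.

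For $M$ compact and $E=H^s$ with $s>1+\frac n2$, this is the identity component of the group used by Ebin--Marsden \cite{EM} in fluid mechanics; see also Inci--Kappeler--Topalov \cite{IKT}. For $n=1$ and $E=W^{2,1}$, it consists of the diffeomorphisms with absolutely continuous derivative.

\subsection{The problem}
For the classes $C^r$, Epstein \cite{Ep} reduced simplicity to perfectness. Thurston \cite{Th}, building on a theorem of Herman, proved perfectness for $r=\infty$. Mather \cite{Ma1,Ma2} proved it for all finite $r\ne n+1$; see Chang--Kim--Koberda \cite{CKK} for an extension to tame moduli of continuity. Mather's argument rescales a diffeomorphism by a factor $A$ and rearranges the pieces, which multiplies the norm by $A^{n+1-r}$. At $r=n+1$ nothing is gained.

Mather \cite{Ma3} also found a group at this index which is not perfect: the $C^1$ diffeomorphisms of the line whose derivative has bounded variation. His homomorphism measures the total mass of the singular part of $d\log f'$. It is specific to dimension one, and it vanishes on diffeomorphisms of class $W^{2,1}$. Related groups defined by $\beta$-variation were studied by Tsuboi \cite{Ts2}. These works lead to the following question.

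\medskip\noindent
{\bf Q:} {\it For which $(s,p)$ is the group of $W^{s,p}$ diffeomorphisms simple? In particular, is the index $n+1$ a true exception?}
\medskip

We know of no published answer, even for $H^s$. We give a complete one for $p<\infty$. Away from $s=n+1$ Mather's scaling is still available, so the main issue is the line $s=n+1$. There the answer depends on $p$.

The positive part starts from the paracomposition of Alinhac \cite{Al}, in the global and quantitative form developed by Nguyen \cite{Ng} for water waves. In \cite{Ng}, the $l$-th dyadic block of $u$ is composed with the truncation of a rough change of variables $\kappa$ at the same frequency. What is left of $u\circ\kappa$ is linear in the high frequencies of $\kappa$, with a coefficient of size $\|\nabla u\|_\infty$. From this decomposition we deduce in Section \ref{s:para} that a product of arbitrarily many small diffeomorphisms obeys, at every frequency, the triangle inequality up to a fixed constant.

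In Section \ref{s:contr} we cut a diffeomorphism into many small factors and conjugate each by a random translation. The new product is essentially a martingale. When $p>1$ it is much smaller than the original one, whatever the scaling. An iteration and an infinite product then give perfectness.

For $p=1$ there is no such gain. In Section \ref{s:obstr} we show that the Jacobian of a product of commutators of class $W^{n+1,1}$ cannot have an isolated peak which decays too slowly. The theorems are deduced in Section \ref{s:proofs}.

\subsection{Main results}
\begin{theo}\label{th:simple}
If $(s,p)\ne(n+1,1)$, then $\cD^E(M)$ is perfect and simple.
\end{theo}

To state the second result, take coordinates on a ball $\{|x|<1\}$ centered at a point $o\in M$. For $0<\beta<1$, choose $A_\beta\in C^\infty(\xR)$ such that $A_\beta'<1$, $A_\beta(t)=0$ for $t\le1$, and $A_\beta(t)=(\log t)^{-\beta}$ for large $t$. Set
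\begin{equation}\label{fbeta}
f_\beta(x)=\exp\Big(A_\beta\big(\log\tfrac1{|x|}\big)\Big)\,x,\qquad f_\beta(o)=o,
\end{equation}
and extend $f_\beta$ by the identity. This map is smooth away from $o$.

\begin{theo}\label{th:notperfect}
Let $E=W^{n+1,1}$ or $E=B^{n+1}_{1,1}$, and let $G=\cD^E(M)$. The maps $f_\beta$, $0<\beta<1$, belong to $G$, and their classes in $G/[G,G]$ are linearly independent over $\xZ$. In particular, $G$ is neither perfect nor simple.
\end{theo}

Together these theorems answer question {\bf Q}.

\begin{coro}
Let $s>1$ and $1\le p<\infty$. The group $\cD^{W^{s,p}}(M)$ is simple if and only if $(s,p)\ne(n+1,1)$.
\end{coro}

\begin{rema}
For instance, the orientation-preserving circle diffeomorphisms with $f''\in L^p$ form a simple group for $1<p<\infty$, but not for $p=1$.
\end{rema}

\begin{rema}\label{rem:smooth}
In Theorem \ref{th:notperfect}, every nontrivial normal subgroup of $G$ contains all the smooth elements of $G$. Hence the obstruction is invisible to any homomorphism that is continuous under smooth approximation.
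\end{rema}

\begin{rema}
We do not determine the whole abelianization in Theorem \ref{th:notperfect}. Nor do we treat $p=\infty$ or the Besov spaces with $q>p$.
\end{rema}

\section{Preliminaries on dyadic analysis}
\subsection{Frequency envelopes}
Fix an integer $N\ge s+1$. Outside Section \ref{s:obstr}, $C$ denotes a constant depending only on $n$ and $E$. We write $B_R$ for the closed ball of radius $R$ centered at $0$. The standard facts (F1)--(F6) are listed in Appendix 1.

Let $1=\sum_{l\ge0}\Delta_l$ be a Littlewood--Paley partition and $S_l=\Delta_0+\dots+\Delta_l$. In case (B) we use the frequency envelope (a notion due to Tao \cite{Tao})
\[
c_j(u)=\sum_{l\ge0}2^{-|j-l|/2}\,2^{ls}\|\Delta_lu\|_p,\qquad j\ge0.
\]
In case (S) we set $q=1$, $c_0(u)=\|u\|_{W^{s,p}}$, and $c_j=0$ for $j\ge1$. In both cases the $c_j$ are translation-invariant seminorms, and we may take
\[
\|u\|_E=\|(c_j(u))_j\|_{\ell^q}.
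\]

\begin{nota}
Let $E_c$ be the space of compactly supported elements of $E\cap C^1$, scalar or vector-valued. We set
\[
\|u\|=\|u\|_E+\|u\|_{C^1},\qquad \delta(f)=\|f-\id\|.
\]
We fix $\rho\in C_c^\infty$, supported in $B_1$, with $\rho\ge0$ and $\int\rho=1$. We put $\rho_h=h^{-n}\rho(\cdot/h)$.
\end{nota}

\subsection{Sums with a common envelope}
\begin{lemm}\label{sums}
Let $b\in\ell^q$, and let $v_1,\dots,v_d\in E$ satisfy $c_j(v_i)\le b_j$ for all $i,j$.

$(i)$ If the supports of the $v_i$ are at mutual distance at least $1$, then $\|\sum v_i\|_E\le Cd^{1/p}\|b\|_{\ell^q}$.

$(ii)$ Suppose that $p>1$, that the $v_i$ are random and form a martingale difference sequence, and that $b$ is deterministic. Then $\mathbb E\|\sum v_i\|_E\le Cd^{1/r}\|b\|_{\ell^q}$, where $r=\min(p,2)$.
\end{lemm}
\begin{proof}
$(i)$ Case (S) is clear. In case (B), let $\omega$ be the modulus of smoothness defined in (F2). Bernstein's inequality gives
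\[
\omega(v_i,2^{-j})\le C\sum_l\min(1,2^{(l-j)N})\|\Delta_lv_i\|_p\le C2^{-js}b_j,
\]
and also $\|v_i\|_p\le b_0$. If $2^{-j}\le1/(4N)$, the $N$-th differences of the $v_i$ with step at most $2^{-j}$ have disjoint supports. Thus $\omega(\sum v_i,2^{-j})\le Cd^{1/p}2^{-js}b_j$, and (F2) applies.

$(ii)$ In case (S), apply (F6) to each derivative. In case (B), apply it to the sequence $(\Delta_jv_i)_i$. Since $q\le p$, we get
\[
\mathbb E\big\|\Delta_j\textstyle\sum_i v_i\big\|_p^q\le C\big(d^{1/r}2^{-js}b_j\big)^q.
\]
Multiply by $2^{jsq}$ and sum over $j$.
\end{proof}

\section{Paracomposition estimates at each frequency}\label{s:para}
\subsection{Motivations}
If $g_i=\id+X_i$ and $\kappa_i=g_i\cdots g_1$, with $\kappa_0=\id$, then
\begin{equation}\label{telescope}
\kappa_d-\id=\sum_{i=1}^dX_i\circ\kappa_{i-1}.
\end{equation}
We want to apply Lemma \ref{sums} to such sums. The maps $\kappa_i$ are as rough as the $X_i$, and they will be random. We therefore need an envelope for the terms of \eqref{telescope} that is uniform over all these changes of variables.

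\subsection{Statement of the estimates}
\begin{prop}\label{tame}
There exist $0<2\eta_1\le\eta_0\le\frac14$ such that the following holds for $u,Y\in E_c$ and $\kappa=\id+Y$.

$(i)$ (Composition) If $\|\nabla Y\|_\infty\le\eta_0$, then $u\circ\kappa\in E_c$ and, for every $j$,
\begin{equation}\label{eq:tame}
c_j(u\circ\kappa)\le C\big(c_j(u)+\|\nabla u\|_\infty\,c_j(Y)\big).
\end{equation}

$(ii)$ (Inversion) If $\|\nabla Y\|_\infty\le\eta_1$, then $\kappa^{-1}-\id\in E_c$ and $c_j(\kappa^{-1}-\id)\le Cc_j(Y)$.

$(iii)$ (Products) If $X_i\in E_c$ and $\sum_i\|\nabla X_i\|_\infty\le\eta_1$, then in \eqref{telescope}
\[
c_j(\kappa_d-\id)\le C\sum_ic_j(X_i),\qquad \delta(\kappa_d)\le C\sum_i\delta(g_i).
\]
\end{prop}

In particular there is $\eps_0>0$ such that $\delta(\kappa)\le\eps_0$ implies
\begin{equation}\label{small}
\|u\circ\kappa\|\le C\|u\|,\qquad\delta(\kappa^{-1})\le C\delta(\kappa).
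\end{equation}

\begin{coro}[Slicing]\label{slice}
Let $f=\id+X$, where $X\in E_c$ is supported in $B_R$ and $\|\nabla X\|_\infty\le\eta_1$. For every $d\ge1$ we can write $f=g_d\cdots g_1$, where $g_i=\id+X_i$ is supported in $B_R$ and
\[
d\,c_j(X_i)\le Cc_j(X),\qquad d\|X_i\|_\infty\le\|X\|_\infty,\qquad d\|\nabla X_i\|_\infty\le2\|\nabla X\|_\infty.
\]
\end{coro}

\begin{coro}[Conjugation]\label{conj}
Let $\psi$ be a smooth diffeomorphism of $\xR^n$. Let $\Lambda\ge1$ bound the derivatives of orders $1,\dots,N+1$ of $\psi$ on $B_{R+1}$ and of $\psi^{-1}$ on $\psi(B_{R+1})$. If $f$ is supported in $B_R$ and $\delta(f)\le\eps_0$, then
\[
\delta(\psi f\psi^{-1})\le C_R\Lambda^C\delta(f).
\]
\end{coro}

\subsection{Proof of the estimates}
\begin{proof}[Proof of Proposition \ref{tame}]
{\bf Step 1.} Part $(i)$ in case (B). Choose $\eta_0$ so that $\|\nabla S_lY\|_\infty\le\frac12$ for all $l$, and set $\kappa^l=\id+S_lY$. Since $(S_lu)\circ\kappa^l$ tends to $u\circ\kappa$ uniformly, telescoping gives
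\begin{equation}\label{decomp}
u\circ\kappa=\sum_{l\ge0}(\Delta_lu)\circ\kappa^l+\sum_{l\ge0}m_l\cdot\Delta_{l+1}Y,\qquad
m_l=\int_0^1(\nabla S_lu)\circ(\kappa^l+t\Delta_{l+1}Y)\,dt.
\end{equation}
This is the decomposition behind the linearization theorem in \cite{Al} and \cite[Section 3]{Ng}.

For $k\ge1$, the $k$-th derivatives of $\kappa^l$ are $O(2^{l(k-1)})$, and the Jacobian of $\kappa^l$ is at least $2^{-n}$. The chain rule and Bernstein's inequality then give, for $0\le k\le N$,
\[
\|\nabla^k((\Delta_lu)\circ\kappa^l)\|_p\le C2^{lk}\|\Delta_lu\|_p,\qquad
\|\nabla^km_l\|_\infty\le C2^{lk}\|\nabla u\|_\infty.
\]
Let $w_l$ be the sum of the two terms of index $l$ in \eqref{decomp}. We obtain
\[
\|\nabla^kw_l\|_p\le C2^{l(k-s)}a_l,\qquad a_l=2^{ls}\big(\|\Delta_lu\|_p+\|\nabla u\|_\infty\|\Delta_{l+1}Y\|_p\big).
\]
Use $k=0$ when $j\le l$ and $k=N$ when $j>l$. As $1\le s\le N-1$, this gives $2^{js}\|\Delta_jw_l\|_p\le C2^{-|j-l|}a_l$. Now \eqref{eq:tame} follows, because the convolution of $2^{-|\cdot|}$ with $2^{-|\cdot|/2}$ is at most $C2^{-|\cdot|/2}$.

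{\bf Step 2.} Part $(ii)$ in case (B). The field $Z=\kappa^{-1}-\id$ satisfies $Z=-Y\circ\kappa^{-1}$ and $\|\nabla Z\|_\infty\le2\eta_1$. If $Y$ is smooth, so is $Z$, and \eqref{eq:tame} gives
\[
c_j(Z)\le Cc_j(Y)+C\eta_1c_j(Z).
\]
We choose $\eta_1$ small and absorb the last term. For general $Y$, apply this to $\rho_h*Y$. The corresponding inverses converge uniformly, with supports in a fixed ball, and Fatou's lemma concludes.

{\bf Step 3.} Parts $(i)$ and $(ii)$ in case (S). Suppose first that $u$ and $Y$ are smooth. Derivatives of order $0$ and $1$ are estimated by a change of variables. For $2\le k\le s$, $\nabla^k(u\circ\kappa)$ is a sum of terms
\[
(\nabla^{1+a_0}u)\circ\kappa\ \prod_{i\ge1}\nabla^{1+a_i}\kappa,\qquad\sum_{i\ge0}a_i=k-1.
\]
Apply H\"older's inequality with exponents $p(k-1)/a_i$, and then (F5) to $\nabla u$ and $\nabla Y$. With $\vartheta=a_0/(k-1)$, the $L^p$ norm of such a term is at most
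\[
C\|\nabla^ku\|_p^{\vartheta}\big(\|\nabla u\|_\infty\|\nabla^kY\|_p\big)^{1-\vartheta}.
\]
Similarly, $\nabla^k\kappa^{-1}$ is a sum of terms $\big(F(\nabla Y)\prod\nabla^{1+a_i}Y\big)\circ\kappa^{-1}$, with $F$ smooth, $a_i\ge1$ and $\sum a_i=k-1$. Their $L^p$ norms are at most $C\|\nabla^kY\|_p$.

For general $u$ and $Y$, mollify. Each factor above converges in the Lebesgue space in which it was estimated. So the derivatives converge in $L^p$, also when $p=1$.

{\bf Step 4.} Part $(iii)$. Put $Y_i=\kappa_i-\id$. The chain rule gives $\|\nabla Y_i\|_\infty\le2\sum_l\|\nabla X_l\|_\infty\le\eta_0$. By \eqref{telescope} and \eqref{eq:tame},
\[
c_j(Y_i)\le\big(1+C\|\nabla X_i\|_\infty\big)c_j(Y_{i-1})+Cc_j(X_i).
\]
Iterating proves the first estimate. The second follows, since also $\|Y_d\|_\infty\le\sum\|X_i\|_\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{slice}]
Let $h_i=\id+\frac idX$ and $g_i=h_ih_{i-1}^{-1}$. Then $X_i=\frac1dX\circ h_{i-1}^{-1}$, and we apply parts $(i)$ and $(ii)$ of Proposition \ref{tame}.
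\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
Write $f=\id+X$. Let $\chi$ be smooth, equal to $1$ on $B_R$ and supported in $B_{R+1}$. Then
\[
\psi f\psi^{-1}-\id=(\chi W)\circ\psi^{-1},\qquad W=\Big(\int_0^1(\chi D\psi)\circ(\id+tX)\,dt\Big)X.
\]
By \eqref{small} and (F1), $\|W\|\le C_R\Lambda\|X\|$. The operator $v\mapsto(\chi v)\circ\psi^{-1}$ has norm at most $C_R\Lambda^C$ on $C^1$ and on $W^{k,p}$ for $0\le k\le N$. By interpolation, the same is true on $E$.
\end{proof}

\section{The contraction estimate}\label{s:contr}
Throughout this section $(s,p)\ne(n+1,1)$. We write $\exp Z$ for the time-one map of a vector field $Z$.

\begin{prop}\label{contr}
There exist $R\ge2$, an integer $K$, a number $\eps_1>0$, and a $C^\infty$-bounded set $\mathcal Z$ of vector fields supported in $B_R$, with the following property. If $f$ is supported in $B_1$ and $\delta(f)\le\eps\le\eps_1$, then
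\begin{equation}\label{move}
f=[u_1,v_1]\cdots[u_K,v_K]\,\tilde f,
\end{equation}
where $\tilde f$ is supported in $B_1$, $\delta(\tilde f)\le\eps/2$, and
\begin{equation}\label{admissible}
\begin{gathered}
u_i,v_i\text{ are supported in }B_R,\qquad\delta(v_i)\le K\eps,\\
\text{either }\delta(u_i)\le K\eps\text{ or }u_i\in\exp\mathcal Z.
\end{gathered}
\end{equation}
\end{prop}

We write $f\rightsquigarrow\tilde f$ when \eqref{move} and \eqref{admissible} hold with $R,K,\mathcal Z$ independent of $f$ and $\eps$. These data may depend on the parameters $A,d,h,t$ used below, all of which are fixed before $\eps_1$. A bounded number of such moves can be chained.

\subsection{Two moves}
\begin{lemm}\label{rearr}
Let $f=g_d\cdots g_1$, where $d$ is bounded, the $g_i$ are supported in a fixed ball, and $\delta(g_i)=O(\eps)$. Let each $a_i$ be a translation or a positive homothety, taken from a fixed compact set. Then, for small $\eps$,
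\[
f\rightsquigarrow(a_dg_da_d^{-1})\cdots(a_1g_1a_1^{-1}).
\]
\end{lemm}
\begin{proof}
On the fixed ball, $a_i$ agrees with the time-one map of an affine field cut off outside a larger fixed ball. We replace $a_i$ by this map, which does not change $a_ig_ia_i^{-1}$. We put all these fields and their opposites in $\mathcal Z$.

Now change one factor at a time. If $\tilde g=aga^{-1}$ and $w=g\tilde g^{-1}$, then $w=[a^{-1},\tilde g]$ and
\[
PgQ=[P,w]\,[a^{-1},\tilde g]\,P\tilde gQ.
\]
By Section \ref{s:para}, $\delta(P)$, $\delta(w)$ and $\delta(\tilde g)$ are $O(\eps)$.
\end{proof}

The second move removes the low frequencies.

\begin{lemm}\label{low}
Fix $0<h<1$. If $f$ is supported in $B_1$ and $\delta(f)\le\eps$, with $\eps$ small, then $f\rightsquigarrow\id+X$, where
\begin{equation}\label{high}
\supp X\subset B_3,\qquad\|X\|\le C\eps,\qquad\|X\|_\infty\le Ch\eps.
\end{equation}
The constant $C$ does not depend on $h$.
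\end{lemm}
\begin{proof}
The field $Z=\rho_h*(f-\id)$ is supported in $B_2$ and satisfies
\[
\|Z\|\le\eps,\qquad\|f-\id-Z\|_\infty\le Ch\eps,\qquad\|Z\|_{C^{N+2}}\le C_h\eps.
\]
We use the identity
\begin{equation}\label{euler}
(n+1)Z=(Z-x\cdot\nabla Z)+\sum_{k=1}^n\partial_k(x_kZ).
\end{equation}
For small $t>0$ and $1\le k\le n$, set
\[
a_0(x)=e^tx,\qquad a_k(x)=x-t\mathbf e_k,\qquad V_0=\frac Z{(n+1)t},\qquad V_k=\frac{x_kZ}{(n+1)t}.
\]
Then $a_k(\id+V_k)a_k^{-1}=\id+V_k^t$, where $V_0^t=e^tV_0(e^{-t}\cdot)$ and $V_k^t=V_k(\cdot+t\mathbf e_k)$ for $k\ge1$. Hence
\[
[a_k,\id+V_k]=\id+(V_k^t-V_k)\circ(\id+V_k)^{-1}.
\]
After cutting off the $a_k$ as in Lemma \ref{rearr}, these $n+1$ commutators satisfy \eqref{admissible}. Their product $w$ is supported in $B_3$. By Taylor's formula and \eqref{euler},
\[
\|w-\id-Z\|_{C^N}\le C_ht\eps+C_{h,t}\eps^2.
\]
Choose $t$, and then $\eps$, so small that $\|w-\id-Z\|\le h\eps$. Then $\delta(w)\le2\eps$ and $\|f-w\|_\infty\le Ch\eps$. So $\id+X=w^{-1}f$ satisfies \eqref{high}.
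\end{proof}

\subsection{Proof of Proposition \ref{contr}}
There are three cases. The first contains the critical index, and the other two adapt the rescalings of \cite{Ma1,Ma2}.

In the first two cases $\|\cdot\|$ is equivalent to $\|\cdot\|_E$, by (F3). There it suffices to show that, for any given $\theta>0$,
\begin{equation}\label{goal}
f\rightsquigarrow\kappa\quad\text{with}\quad\supp\kappa\subset B_4,\quad\delta(\kappa)\le\theta\eps.
\end{equation}
Indeed, conjugation by $x\mapsto x/4$ is allowed by Lemma \ref{rearr}. It brings the support back to $B_1$ and multiplies $\delta$ by at most $C$.

\medskip\noindent
{\bf Case 1:} $s\ge n+1$ and $p>1$. Take $X$ from Lemma \ref{low}, and slice $\id+X$ into $d$ factors $\id+X_i$ by Corollary \ref{slice}. Let $y_1,\dots,y_d$ be independent random vectors with density $\rho$. Define
\[
\kappa_0=\id,\qquad\kappa_i=\big(\id+X_i(\cdot-y_i)\big)\circ\kappa_{i-1}.
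\]
For all $y_i\in B_1$, we have $f\rightsquigarrow\kappa_d$ by Lemma \ref{rearr}, and $\supp\kappa_d\subset B_4$. Proposition \ref{tame} $(iii)$ gives
\[
c_j(\kappa_i-\id)\le Cc_j(X),\qquad\delta(\kappa_i)\le C\eps.
\]
Put $\xi_i=X_i(\cdot-y_i)-\rho*X_i$. By \eqref{telescope},
\[
\kappa_d-\id=\sum_i(\rho*X_i)\circ\kappa_{i-1}+\sum_i\xi_i\circ\kappa_{i-1}.
\]
We have $\|\rho*X_i\|\le C\|X_i\|_\infty\le Ch\eps/d$. By \eqref{small}, the first sum has norm at most $Ch\eps$.

In the second sum, $\xi_i(x)$ depends only on $y_i$ and has mean zero for each $x$, whereas $\kappa_{i-1}$ depends only on $y_1,\dots,y_{i-1}$. The terms are thus martingale differences. By \eqref{eq:tame}, they have the deterministic envelope
\[
c_j(\xi_i\circ\kappa_{i-1})\le C\big(c_j(X_i)+\|\nabla X_i\|_\infty c_j(X)\big)\le\frac Cd\,c_j(X).
\]
By Lemma \ref{sums} $(ii)$, some choice of the $y_i$ gives
\[
\delta(\kappa_d)\le C\big(h+d^{\frac1r-1}\big)\eps.
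\]
Since $r>1$, we get \eqref{goal} by taking $d$ large and $h$ small.

\medskip\noindent
{\bf Case 2:} $s>n+1$ and $p=1$. Take $X$ from Lemma \ref{low} and conjugate by $x\mapsto Ax$, with $A>1$. This gives $\id+W$, where $W=AX(\cdot/A)$. By (F2) and \eqref{high},
\[
\|W\|\le C\big(A^{n+1}h+A^{n+1-s}\big)\eps.
\]
Let $\chi_1,\dots,\chi_d$ be the members of the partition of unity in (F4) whose supports meet $B_{3A}$, with $\supp\chi_i\subset\nu_i+B_1$. Then $\sum\|\chi_iW\|\le C\|W\|$. Set
\[
h_i=\id+(\chi_1+\dots+\chi_i)W,\qquad g_i=h_ih_{i-1}^{-1}=\id+(\chi_iW)\circ h_{i-1}^{-1}.
\]
We have $\id+W=g_d\cdots g_1$ and $\supp g_i\subset\nu_i+B_2$. By \eqref{small}, $\sum\delta(g_i)\le C\|W\|$.

Conjugate each $g_i$ by the translation by $-\nu_i$, and let $\kappa$ be the product of the conjugates. It is supported in $B_2$, and $\delta(\kappa)\le C\|W\|$ by Proposition \ref{tame} $(iii)$. We get \eqref{goal} by taking $A$ large and then $h$ small.

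\medskip\noindent
{\bf Case 3:} $s<n+1$. Let $A$ be a large integer, and slice $f$ into $d=A^n$ factors. Translate them by the $d$ vectors of $\{0,3,\dots,3(A-1)\}^n$, one for each factor. The supports are then at mutual distance at least $1$. By Lemma \ref{sums} $(i)$, the product $\id+W$ satisfies
\[
\|W\|_E\le CA^{\frac np-n}\eps,\qquad\|W\|_{C^1}\le CA^{-n}\eps.
\]
It is supported in $B_\lambda$, where $\lambda=3nA$. Its conjugate $\tilde f=\id+\lambda^{-1}W(\lambda\,\cdot)$ is supported in $B_1$, and $f\rightsquigarrow\tilde f$. By (F2),
\[
\delta(\tilde f)\le C\big(A^{s-1-n}+A^{-n}\big)\eps,
\]
which is at most $\eps/2$ for large $A$. \qed

\subsection{Summing the commutators}
Iterating Proposition \ref{contr} produces infinitely many commutators. We collect them by infinite repetition on disjoint supports, a device used for instance in \cite{Ma0,Se,Ts1}. To preserve regularity, we must first make both entries of each commutator small.

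\begin{prop}\label{two}
If $f$ is supported in $B_1$ and $\delta(f)$ is small enough, then $f$ is a product of two commutators in $\cD^E(\xR^n)$.
\end{prop}
\begin{proof}
Let $\delta(f)\le\eps$. Proposition \ref{contr} gives $f_0=f,f_1,f_2,\dots$ with $\delta(f_k)\le2^{-k}\eps$. Each $f_kf_{k+1}^{-1}$ is a product of $K$ commutators satisfying \eqref{admissible} with $2^{-k}\eps$ in place of $\eps$.

{\bf Step 1.} Small entries. For any $b,g$ in a group, and $\hat g=bgb^{-1}$, direct expansion gives
\begin{equation}\label{halve}
[b^2,g]=[b,\hat gg]\,[\hat g,g].
\end{equation}
Let $b=\exp(tZ)$, with $Z\in\mathcal Z$ and $0\le t\le1$. By Section \ref{s:para}, there is a constant $L\ge2$ such that
\[
\delta(\hat g)+\delta(\hat gg)\le L\delta(g)
\]
for all such $b$ and all small $g$ supported in $B_R$. Choose $0<\tau\le\frac12$ with $L^\tau\le\sqrt2$.

Consider a commutator $[\exp Z,v]$ occurring at stage $k$. Apply \eqref{halve} $m=\lfloor\tau k\rfloor$ times, halving the field each time. We get $m+1$ commutators. One entry is $\exp(2^{-m}Z)$, of size $O(2^{-\tau k})$. All the other entries, including those at intermediate steps, have size at most
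\[
L^mK2^{-k}\eps\le K2^{-k/2}\eps.
\]
In particular they stay small if $\eps$ is small.

After adding trivial commutators, $f_kf_{k+1}^{-1}$ is thus a product of exactly $K(k+1)$ commutators. Their entries are supported in $B_R$ and have size $O(2^{-\tau k})$. List all these commutators in order as $[u_l,v_l]$, $l\ge0$, and define $F_l$ by
\begin{equation}\label{chain}
F_0=f,\qquad F_l=[u_l,v_l]F_{l+1}.
\end{equation}
If $l$ belongs to stage $k$, then $l\le K(k+1)^2$. Also $\delta(F_l)=O(k2^{-\tau k})$ for large $k$, by Proposition \ref{tame}. Hence $\delta(u_l)$, $\delta(v_l)$ and $\delta(F_l)$ decay faster than any power of $l$.

{\bf Step 2.} The shift. Put $y=x_1+2R$. Let $\phi$ be the time-one map of a smooth compactly supported field equal to $-R^{-1}y^2\partial_1$ on $[-3R,3R]^n$. On $B_{R+1}$, the map $\phi^l$ fixes $x_2,\dots,x_n$ and sends $y$ to $y/(1+ly/R)$. That is, it adds $l$ to $R/y$.

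On $B_R$ we have $\frac13\le R/y\le1$, so the sets $\phi^l(B_R)$, $l\ge0$, are disjoint. The explicit formula also shows that Corollary \ref{conj} applies to $\phi^l$, with $\Lambda$ polynomial in $l$.

Let $(g_l)$ be a sequence in $\cD^E(\xR^n)$, supported in $B_R$, such that $\delta(g_l)$ decays faster than any power of $l$. Then the series
\[
\Phi\big((g_l)\big)=\id+\sum_{l\ge0}\big(\phi^lg_l\phi^{-l}-\id\big)
\]
converges absolutely for $\|\cdot\|$. Its sum is the product of finitely many of the maps $\phi^lg_l\phi^{-l}$ with a compactly supported map of small size. So it belongs to $\cD^E(\xR^n)$. Since the supports are disjoint, $\Phi$ respects termwise products and inverses.

{\bf Step 3.} Set $U=\Phi((u_l))$, $V=\Phi((v_l))$ and $H=\Phi((F_{l+1}))$. By \eqref{chain}, $\Phi((F_l))=[U,V]H$. By the definition of $\Phi$, we also have $\Phi((F_l))=f\,\phi H\phi^{-1}$. Therefore $f=[U,V]\,[H,\phi]$.
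\end{proof}

\section{The obstruction in $W^{n+1,1}$}\label{s:obstr}
Equip $M$ with a Riemannian metric which is Euclidean near $o$ in the chosen coordinates. We denote its distance by $d$. Functions of $W^{n,1}$ are continuous, by (F3). The goal of this section is the following linear statement.

\begin{prop}\label{peak}
Let $v_1,\dots,v_K\in W^{n,1}(M)$ have compact support. Let $\gamma_1,\dots,\gamma_K$ be compactly supported $C^1$ diffeomorphisms, orientation-preserving if $n=1$. Assume that
\[
u=\sum_{k=1}^K(v_k\circ\gamma_k-v_k)
\]
is $C^1$ on $M\setminus\{o\}$, and that $u(x)=\alpha(\log\frac1{|x|})$ near $o$, where $\alpha(t)\to0$ and $\alpha'(t)=O(1/t)$ as $t\to\infty$. Then $\alpha(t)=O(1/\log t)$.
\end{prop}

The idea is to test $u$ against a weight on the orbit of $o$ which equals $L$ at $o$ and changes by at most $1$ under each $\gamma_k$. Points of the orbit may be extremely close to each other, so at each scale we group them into clusters.

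The difference between $p=1$ and $p>1$ has a linear precedent. Translation-invariant linear forms on $L^p$ of the circle are continuous for $1<p<\infty$ (Meisters--Schmidt \cite{MS}, Bourgain \cite{Bo}), but need not be for $p=1$ (Saeki \cite{Sa}).

In this section, constants may depend on $M$, the $v_k$ and the $\gamma_k$.

\subsection{Averages on annuli}
Let $\mathcal K$ be the union of $\{o\}$ and the supports of the $\gamma_k$. It is compact and invariant under the $\gamma_k$. Fix an integer $b\ge3$ such that all the $\gamma_k^{\pm1}$ are $e^{b-3}$-Lipschitz.

Fix a smooth function $\varphi$, compactly supported in $\{\frac12<|y|<1,\ y_1>0\}$, such that $\int\varphi P=P(0)$ for every polynomial $P$ of degree less than $n$. At each $x\in\mathcal K$, identify $T_xM$ with $\xR^n$ by an orthonormal frame, positively oriented if $n=1$. For integers $\sigma\ge\sigma_*$, with $\sigma_*$ large, set
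\[
m_\sigma v(x)=\int v\big(\exp_x(e^{-\sigma}y)\big)\varphi(y)\,dy,\qquad
\cA_\sigma(x)=\{z:\ e^{-\sigma-b}<d(x,z)<e^{-\sigma+b}\}.
\]
If $n=1$, we keep only the half of $\cA_\sigma(x)$ to the right of $x$. Thus $\cA_\sigma(x)$ is always connected. Write $|v|_n=\sum_{i\le n}|\nabla^iv|$.

\begin{lemm}\label{annuli}
Let $v=v_k$ and $\gamma=\gamma_k$. Uniformly in $x,x'\in\mathcal K$ and $\sigma\ge\sigma_*$, we have:

$(i)$ $|m_{\sigma+1}v(x)-m_\sigma v(x)|\le C\int_{\cA_\sigma(x)}|v|_n$;

$(ii)$ $\sum_{\sigma\ge\sigma_*}\osc_{\cA_\sigma(x)}v\le C$;

$(iii)$ if $d(\gamma x,x')\le e^{-\sigma-b}$, then $|m_\sigma(v\circ\gamma)(x)-m_\sigma v(x')|\le C\osc_{\cA_\sigma(x')}v$.
\end{lemm}
\begin{proof}
For $(i)$ and $(ii)$ we use normal coordinates $y$ at $x$ and rescale the annulus to unit size.

$(i)$ The functional $m_{\sigma+1}-m_\sigma$ is supported in the annulus and annihilates polynomials of degree less than $n$. Poincar\'e's inequality bounds it by $C\int_{\cA_\sigma(x)}|\nabla^nv|$, an integral which is invariant under rescaling.

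$(ii)$ The embedding $W^{n,1}\subset L^\infty$ and Poincar\'e's inequality give
\[
\osc_{\cA_\sigma(x)}v\le C\sum_{i=1}^n\int_{\cA_\sigma(x)}|y|^{i-n}|\nabla^iv|\,dy.
\]
These annuli have bounded overlap. For compactly supported $w$ and $a<n$, the identity $\operatorname{div}(y|y|^{-a})=(n-a)|y|^{-a}$ yields Hardy's inequality
\[
(n-a)\int|y|^{-a}|w|\le\int|y|^{1-a}|\nabla w|.
\]
Multiply $v$ by a fixed cutoff in the chart and apply this repeatedly. The sum over $\sigma$ is then at most $C\|v\|_{W^{n,1}}$.

$(iii)$ Suppose that $\frac12e^{-\sigma}<d(x,z)<e^{-\sigma}$. Then
\[
\tfrac12e^{3-\sigma-b}<d(\gamma x,\gamma z)<e^{-\sigma+b-3}.
\]
Hence $\gamma z\in\cA_\sigma(x')$, where for $n=1$ we take $z$ to the right of $x$. So both averages integrate $v$ against signed measures on $\cA_\sigma(x')$, of mass $1$ and of total variation at most $\|\varphi\|_1$.
\end{proof}

\subsection{Proof of Proposition \ref{peak}}
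Let $L\ge1$, $B\ge2b$ and $j_0\ge1$ be integers, with $j_0B$ large. The constants below do not depend on them. We consider only indices $j\ge j_0$.

{\bf Step 1.} Blocks of scales. Define
\[
\mu_j=\frac1B\sum_{jB\le\sigma<(j+1)B}m_\sigma,\qquad D_j=\mu_j-\mu_{j+1}.
\]
Then $D_j$ is a combination, with coefficients in $[0,1]$, of the differences $m_\sigma-m_{\sigma+1}$ for $jB\le\sigma<(j+2)B$. By Lemma \ref{annuli} $(i)$,
\begin{equation}\label{Dj}
|D_jv_k(x)|\le C\int_{\Omega_j(x)}|v_k|_n,\qquad\Omega_j(x)=\{z:\ e^{-(j+2)B-b}<d(x,z)<e^{-jB+b}\}.
\end{equation}

{\bf Step 2.} Clusters. For $x$ in the orbit of $o$, let $\ell(x)$ be the least length of a word in the $\gamma_k^{\pm1}$ sending $o$ to $x$. Put
\[
S=\{x:\ell(x)\le L\},\qquad w=L-\ell\ \text{ on }S,\qquad P=(2K+1)^L.
\]
The set $S$ has at most $P$ elements.

Call $j$ \emph{good} if no distance between two points of $S$ lies in $[e^{-(j+4)B},e^{-(j-2)B}]$. At most $7P^2$ indices are not good. For good $j$, the relation $d(x,x')<e^{-(j+4)B}$ is an equivalence on $S$. Its classes, which we call clusters, are more than $e^{-(j-2)B}$ apart. Choose in each cluster a point where $w$ is largest, and let $S_j$ be the set of chosen points. Note that $o\in S_j$.

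For a fixed good $j$, the sets $\Omega_j(x)$, $x\in S_j$, are disjoint. A point $z$ in one of them satisfies
\[
e^{-(j+3)B}\le\dist(z,S)\le e^{-(j-1)B},
\]
which leaves at most five values of $j$ for a given $z$. Hence \eqref{Dj} gives
\begin{equation}\label{carleson}
\sum_{j\text{ good}}\ \sum_{x\in S_j}|D_jv_k(x)|\le C.
\end{equation}
It is essential that this bound does not depend on the size of $S$.

{\bf Step 3.} Almost invariance of the weight. Fix a good $j$, and let $\gamma=\gamma_k$ and $v=v_k$. If $x\in S_j$ and $w(x)\ge1$, then $\gamma x\in S$. Let $\pi x\in S_j$ be the chosen point in the cluster of $\gamma x$. Since $\gamma^{\pm1}$ is $e^b$-Lipschitz, it cannot send two points of one cluster into different clusters. So $\pi$ is injective.

Define $w'$ on $S_j$ by $w'(\pi x)=w(x)$, and by $w'=0$ off the image of $\pi$. We claim that
\begin{equation}\label{weight}
|w'-w|\le1\quad\text{on }S_j.
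\end{equation}
First, $w(\pi x)\ge w(\gamma x)\ge w(x)-1$, so $w'\le w+1$. Conversely, let $x'\in S_j$ with $w(x')\ge2$, and let $x$ be the chosen point in the cluster of $\gamma^{-1}x'$. Then $w(x)\ge w(x')-1\ge1$ and $\pi x=x'$. Thus $w'(x')\ge w(x')-1$. This last inequality is trivial when $w(x')\le1$, so \eqref{weight} holds.

Lemma \ref{annuli} $(iii)$ applies with $x'=\pi x$ for every $\sigma$ occurring in $D_j$. Together with \eqref{weight}, it yields
\[
\Big|\sum_{x\in S_j}w(x)D_j(v\circ\gamma-v)(x)\Big|
\le\sum_{x\in S_j}|D_jv(x)|+\frac{CL}B\sum_{x\in S}\ \sum_{jB\le\sigma<(j+2)B}\osc_{\cA_\sigma(x)}v.
\]
Sum over $k$ and over good $j$. By \eqref{carleson} and Lemma \ref{annuli} $(ii)$,
\begin{equation}\label{upper}
\sum_{j\text{ good}}\Big|\sum_{x\in S_j}w(x)D_ju(x)\Big|\le C+\frac{CLP}B.
\end{equation}

{\bf Step 4.} The contribution of $o$. The hypotheses give $|\nabla u(z)|\le C/d(z,o)$. If $x\in S_j\setminus\{o\}$, then $d(x,o)>e^{-(j-2)B}$, and therefore
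\[
|D_ju(x)|\le\frac{Ce^{-jB}}{d(x,o)}.
\]
For fixed $x$, the sum of these bounds over such $j$ is at most $Ce^{-2B}$. Since $w(o)=L$, we deduce from \eqref{upper} that
\[
\sum_{j\text{ good}}|D_ju(o)|\le\frac CL+\frac{CP}B.
\]
The bound on $\alpha'$ gives
\[
|\mu_ju(o)-\alpha(t)|\le C/j\qquad\text{for }jB\le t\le(j+1)B.
\]
In particular $\mu_ju(o)\to0$, so that $\mu_{j_0}u(o)=\sum_{j\ge j_0}D_ju(o)$. Moreover $|D_ju(o)|\le C/j_0$ for every $j$, good or not. Consequently,
\[
|\alpha(t)|\le\frac CL+\frac{CP}B+\frac{CP^2}{j_0}\qquad\text{for }j_0B\le t\le(j_0+1)B.
\]
Given a large $t$, choose $B=\lfloor\sqrt t\rfloor$ and $j_0=\lfloor t/B\rfloor$. Take for $L$ the largest integer such that $P\le t^{1/8}$. We obtain $|\alpha(t)|\le C/\log t+Ct^{-1/4}$. \qed

\section{Proof of Theorems \ref{th:simple} and \ref{th:notperfect}}\label{s:proofs}
\subsection{Proof of Theorem \ref{th:simple}}
By Lemma \ref{frag}, $\cD^E(M)$ is generated by the maps $\psi f\psi^{-1}$, where $\psi:\xR^n\to M$ is a smooth embedding, $f=\id+X$, $X\in E_c$ and $\|\nabla X\|_\infty\le\eta_1$. After composing $\psi$ with a homothety, we may assume that $\supp f\subset B_1$. By Corollary \ref{slice}, we may assume that $\delta(f)$ is as small as we wish. Proposition \ref{two} then shows that $\psi f\psi^{-1}$ is a product of two commutators in the subgroup $G_\psi=\psi\,\cD^E(\xR^n)\,\psi^{-1}$. So $\cD^E(M)$ is perfect.

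Simplicity follows by the classical displacement argument (see \cite{Ep}). Let $\mathcal N$ be a normal subgroup containing some $h\ne\id$, and choose an open set $O\ne\emptyset$ with $h(O)\cap O=\emptyset$. If $u$ and $v$ are supported in $O$, then $hu^{-1}h^{-1}$ commutes with both. Therefore
\[
[u,v]=\big[[u,h],v\big]\in\mathcal N.
\]
Since $M$ is connected, a compactly supported smooth isotopy moves any compact subset of $\psi(\xR^n)$ into $O$. Thus $\mathcal N$ contains $[G_\psi,G_\psi]$ for every $\psi$, and so it contains all the generators. \qed

\medskip
The displacement argument is also valid for $(s,p)=(n+1,1)$. In that case $W^{n+2,1}\subset E$. Applying the first paragraph to $W^{n+2,1}$, we see that a nontrivial normal subgroup of $\cD^E(M)$ contains $\cD^{W^{n+2,1}}(M)$. This proves Remark \ref{rem:smooth}.

\subsection{Proof of Theorem \ref{th:notperfect}}
{\bf Step 1.} We check that $f_\beta\in G$. Write $A=A_\beta$ and $t=\log\frac1{|x|}$. The differential of $f_\beta$ equals $e^{A(t)}(1-A'(t))>0$ in the radial direction and $e^{A(t)}$ in the orthogonal directions. Both numbers tend to $1$ at $o$. So $f_\beta$ is a $C^1$ diffeomorphism. Replacing $A$ by $\lambda A$, $0\le\lambda\le1$, gives an isotopy to the identity.

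Let $a=e^A-1$. Take a smooth $\zeta$, supported in $B_1$ and equal to $1$ on $B_{1/e}$, and put $\zeta_l=\zeta(e^l\cdot)$. Summation by parts gives
\[
f_\beta(x)-x=\sum_{l\ge0}(\zeta_l-\zeta_{l+1})(x)\big(a(t)-a(l)\big)x+\sum_{l\ge1}\big(a(l)-a(l-1)\big)\zeta_l(x)\,x.
\]
Each derivative of $a$ of positive order is $O(t^{-1}(\log t)^{-1-\beta})$. Hence the terms of index $l$ have the form $e^{-l}Y_l(e^lx)$, where $Y_l$ is supported in $B_1$ and
\[
\|Y_l\|_{C^{n+2}}=O\big(l^{-1}(\log l)^{-1-\beta}\big).
\]
By (F2) with $(s,p)=(n+1,1)$, we have $\|e^{-l}Y_l(e^l\cdot)\|_E\le C\|Y_l\|_E$. Both series therefore converge in $E$.

{\bf Step 2.} For $g\in G$, let $J_g$ be the logarithm of the Riemannian Jacobian of $g$. It has compact support. In charts it is a smooth function of $x$, $g(x)$ and $Dg(x)$, which are continuous and locally in $W^{n,1}$. So $J_g\in W^{n,1}(M)$, by (F5). The chain rule reads
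\[
J_{gh}-J_g-J_h=J_g\circ h-J_g.
\]
Let $\mathcal C$ be the additive subgroup of $C_c(M)$ generated by the functions $J_g\circ h-J_g$. Then $g\mapsto J_g+\mathcal C$ is a homomorphism to an abelian group, so it vanishes on $[G,G]$.

Suppose that $f_{\beta_1}^{k_1}\cdots f_{\beta_m}^{k_m}\in[G,G]$, with $\beta_1<\dots<\beta_m$ and $k_1\ne0$. Then $u=\sum k_iJ_{f_{\beta_i}}$ belongs to $\mathcal C$. It is smooth away from $o$, and near $o$ it equals $\alpha(\log\frac1{|x|})$, where
\[
\alpha=\sum_ik_i\big(nA_{\beta_i}+\log(1-A_{\beta_i}')\big).
\]
We have $\alpha(t)\to0$ and $\alpha'(t)=O(1/t)$. Proposition \ref{peak} thus gives $\alpha(t)=O(1/\log t)$. But $\alpha(t)\sim nk_1(\log t)^{-\beta_1}$ and $\beta_1<1$, a contradiction.

This proves the independence, so $G$ is not perfect. Since $G$ is not abelian, it is not simple. \qed

\appendix
\section{Appendix 1: Function spaces}
We use the following standard facts. See \cite{Tr1,Tr2} for (F1)--(F4), \cite{AF,Ni} for the Sobolev inequalities, and \cite{Bu} for (F6).
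\begin{itemize}
\item[(F1)] $E\cap L^\infty$ is a Banach algebra, and $E_{loc}$ is invariant under smooth changes of coordinates. Moreover $B^s_{p,q}=(L^p,W^{N,p})_{s/N,q}$.

\item[(F2)] Let $\tau_h$ be the translation by $h$, and $\omega(u,t)=\sup_{|h|\le t}\|(\tau_h-1)^Nu\|_p$. For each fixed $j_*\in\xZ\cup\{-\infty\}$, the quantity $\|u\|_p+\|(2^{js}\omega(u,2^{-j}))_{j\ge j_*}\|_{\ell^q}$ is an equivalent norm on $B^s_{p,q}$. In case (S), $\|u\|_p+\|\nabla^su\|_p$ is an equivalent norm. Hence, for all $\lambda>0$,
\[
\|u(\lambda\,\cdot)\|_E\le C\lambda^{-n/p}\big(\|u\|_p+\lambda^s\|u\|_E\big).
\]

\item[(F3)] $W^{n,1}$ embeds in the bounded continuous functions, on $\xR^n$ and on bounded Lipschitz domains. We have $W^{n+2,1}\subset B^{n+1}_{1,1}\subset W^{n+1,1}$. The spaces (S) and (B) embed in $C^1$ when $s\ge n+1$.

\item[(F4)] Let $\chi$ be smooth and supported in $B_1$, with $\sum_{\nu\in n^{-1}\xZ^n}\chi(\cdot-\nu)=1$. If $p=1$ (so that $q=1$), then $\sum_\nu\|\chi(\cdot-\nu)u\|_E\le C\|u\|_E$. This is Leibniz's rule in case (S), and it follows by interpolation in case (B).

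\item[(F5)] (Gagliardo--Nirenberg) For integers $1\le a\le m$,
\[
\|\nabla^aw\|_{pm/a}\le C\|w\|_\infty^{1-a/m}\|\nabla^mw\|_p^{a/m}.
\]
Consequently, a smooth function of continuous elements of $W^{m,p}_{loc}$ belongs to $W^{m,p}_{loc}$.

\item[(F6)] Let $1<p<\infty$ and $r=\min(p,2)$. If $w_1,\dots,w_d$ are $L^p$-valued martingale differences with $\|w_i\|_p\le a$, then
\[
\big(\mathbb E\big\|\textstyle\sum w_i\big\|_p^p\big)^{1/p}\le C_p\,d^{1/r}a.
\]
This is Burkholder's inequality $\mathbb E|\sum w_i(x)|^p\le C_p\,\mathbb E(\sum|w_i(x)|^2)^{p/2}$, integrated in $x$.
\end{itemize}

\section{Appendix 2: Fragmentation}
Call a diffeomorphism of $M$ \emph{elementary} if it equals $\psi(\id+X)\psi^{-1}$, extended by the identity, where $\psi:\xR^n\to M$ is a smooth embedding, $X\in E_c$ and $\|\nabla X\|_\infty\le\eta_1$.

\begin{lemm}\label{frag}
$\cD^E(M)$ is a group, and it is generated by the elementary diffeomorphisms.
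\end{lemm}
\begin{proof}
By Proposition \ref{tame} and a cutoff, right composition with an elementary diffeomorphism or its inverse preserves $E_{loc}(M)\cap C^1$. So the group they generate is contained in $\cD^E(M)$.

Conversely, let $f\in\cD^E(M)$. Subdivide finely an isotopy from $\id$ to $f$. Approximate its values at the division points, in $C^1$, by smooth diffeomorphisms $h_0=\id,h_1,\dots,h_m$. Then
\[
f=(fh_m^{-1})(h_mh_{m-1}^{-1})\cdots(h_1h_0^{-1}).
\]
All the factors are of class $E$, supported in a fixed compact set, and as $C^1$-close to the identity as we wish. It is enough to treat one such factor $g$.

Cover the compact set by finitely many sets $\psi_i(B_1)$, where the $\psi_i$ are smooth embeddings of $\xR^n$. Let $\chi$ be smooth, equal to $1$ on $B_2$ and supported in $B_3$. In the chart $\psi_1$, set $g_1=\id+\chi(g-\id)$. This map is elementary.

The map $gg_1^{-1}$ is of class $E$ and $C^1$-close to the identity. It fixes every fixed point of $g$. It also fixes every point of $g(\psi_1(B_2))$, a set which contains $\psi_1(B_1)$. Repeating this in each of the remaining charts, we arrive at the identity.
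\end{proof}

\end{document}
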